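\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\myparagraph}[1]{\vspace{2pt}\noindent{\bf #1~~}}
\newcommand{\vbl}{{\tt vbl}}
\newcommand{\ex}{{\tt ex}}
\newcommand{\calH}{{\cal H}}
\newcommand{\calB}{{\cal B}}
\newcommand{\calV}{{\cal V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\title{\Large\bf An Algorithmic Quantum Lov\'asz Local Lemma for Sparse Hypergraphs,\\
without Commutativity or a Spectral Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Quantum Lov\'asz Local Lemma of Ambainis, Kempe and Sattath states that local
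projectors of small relative rank have a common zero-energy state. The known
polynomial-time algorithms for preparing such a state require either that the
projectors commute, or that every subsystem has an inverse-polynomial spectral gap.

We remove both requirements when the supports of the projectors form a locally sparse
hypergraph. Nothing is assumed about the projectors apart from their rank. For quantum
$k$-SAT with $m$ clauses we obtain a polynomial-time quantum algorithm in two regimes:
for fixed $k$ on every hypergraph of girth $\Omega(\log\log m)$, up to one eighth of
the degree allowed by the existential lemma; and for $k=\Omega(\sqrt{\log m})$ on every
linear hypergraph, up to degree $2^{(1-\delta)k}/(ek)$. In the first regime, with a
smaller constant, we also approximate the dimension of the ground space by a
deterministic classical algorithm. The case of arbitrary hypergraphs remains open.
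\end{abstract}

\section{Introduction}
Let $\calH$ be the state space of $n$ qudits and let $F$ be a set of $m$ {\em flaws}.
A flaw $f$ is given by an orthogonal projector $\Pi_f$ that acts on a small set of
qudits $\vbl(f)$. A vector $\psi\in\calH$ is {\em flawless} if $\Pi_f\psi=0$ for all
$f\in F$. In physical terms, it is a zero-energy state of the Hamiltonian $\sum_f\Pi_f$.

If all projectors are diagonal then this is the variable model of the Lov\'asz Local
Lemma (LLL)~\cite{EL}. Ambainis, Kempe and Sattath~\cite{AKS} showed that the lemma
holds for general projectors, with relative dimension in place of probability: if every
$\Pi_f$ has relative rank at most $p$ and shares qudits with at most $d$ other
projectors, and $ep(d+1)\le1$, then a flawless state exists.

In the classical case a flawless object can be found by the resampling algorithm of
Moser and Tardos~\cite{MT}. Whether a flawless quantum state can be prepared
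efficiently has been open since~\cite{AKS}. Schwarz, Cubitt and
Verstraete~\cite{SCV} and Sattath and Arad~\cite{SA} gave algorithms for
{\em commuting} projectors. Without commutativity a new difficulty appears. Checking a
flaw is a measurement, and it may reintroduce flaws that were checked earlier, even if
the outcome is favorable. Gily\'en and Sattath~\cite{GS} dealt with this by using weak
measurements. Their running time is polynomial in $1/\gamma$, where the
{\em uniform gap} $\gamma$ is the smallest non-zero eigenvalue of any of the operators
$\sum_{f\in S}\Pi_f$, $S\subseteq F$.

The LLL condition gives no control over $\gamma$. Two rank-one projectors sharing a
single qubit can already make it arbitrarily small (see Section~\ref{sec:qsat}).
Moreover, $\gamma$ is a property of exponentially many matrices of exponential size. By
contrast, the hypothesis of the existential lemma involves only ranks and supports.

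This paper gives an algorithm whose hypothesis also involves only ranks and supports.
We obtain the following results.
\begin{itemize}\setlength\itemsep{0pt}
\item We introduce a sparsity condition on the hypergraph of supports, and show that
under this condition a flawless state can be prepared efficiently for {\em arbitrary}
projectors. The output is close to the ground space in trace distance, which in the
absence of a gap is stronger than having low energy. Flaws may be selected by any rule.
\item We deduce polynomial-time algorithms for all hypergraphs of girth
$\Omega(\log\log m)$, losing only a constant factor in the LLL condition, and for all
linear hypergraphs with edges of size $\Omega(\sqrt{\log m})$, losing a small power.
\item Under similar conditions we approximate the dimension of the space of flawless
vectors in deterministic polynomial time.
\end{itemize}
To our knowledge, these are the first such algorithms in the LLL regime that allow
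worst-case non-commuting projectors. They do not settle the general problem. In
particular, they do not cover constant-size supports on hypergraphs with many short
cycles, such as lattices.

\myparagraph{Other related work}
The existential lemma was extended to Shearer's condition by Sattath et
al.~\cite{SMLM}, and He et al.~\cite{HLSZ} proved that this condition is tight when the
local dimension is unbounded. Cubitt and Schwarz~\cite{CS} considered the non-commuting
case under an unproved conjecture. Mann and Waite~\cite{MW} approximate the ground space
dimension for commuting projectors. For general projectors they assume either a gap or
a global stability condition on inclusion-exclusion sums. In the classical setting,
Kolmogorov~\cite{Kolmogorov} showed that if independent steps of a resampling algorithm
can be swapped then any flaw selection rule works. Swapping is also the main tool here,
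but we apply it to products of projectors and not to executions.

\section{Background and preliminaries}
Each qudit has dimension at most $q$, where $q\ge2$, and $|\vbl(f)|\le k$ for all $f$.
For $S\subseteq F$ we denote $\vbl(S)=\bigcup_{f\in S}\vbl(f)$. We write $f\sim g$ if
$f\ne g$ and $\vbl(f)\cap\vbl(g)\ne\varnothing$. The words ``connected'' and
``component'' refer to induced subgraphs of $(F,\sim)$. Let
$\Gamma(f)=\{g\:|\:g\sim f\}$ and $\Gamma^+(S)=S\cup\bigcup_{f\in S}\Gamma(f)$. We
assume that $|\Gamma(f)|\le d$ for all $f$, where $d\ge1$. We abbreviate $S\cup\{f\}$ as
$S+f$ and $S-\{f\}$ as $S-f$. The following bound is standard~\cite[Lemma 2.1]{BCKL}:
\begin{equation}\label{eq:animals}
\mbox{a given flaw lies in at most $(ed)^{t-1}$ connected sets of size $t$.}
\end{equation}

The projectors are given as matrices with entries in $\mathbb Q(i)$. Thus, kernels and
images of operators on few qudits can be computed exactly by Gaussian elimination.

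\subsection{Relative dimension and the existential lemma}
{\em All ranks, traces and dimensions are normalized}, i.e.\ divided by the dimension
of $\calH$. With this convention, $\rk(XY)=\rk X\cdot\rk Y$ and
$\tr(XY)=\tr X\cdot\tr Y$ for operators $X,Y$ acting on disjoint sets of qudits. We
assume that $0<\rk\Pi_f\le p$ for all $f$. In particular, $p\ge q^{-k}$.

For $S\subseteq F$ let $K_S=\bigcap_{f\in S}\ker\Pi_f$, let $P_S$ be the projector onto
$K_S$, and let $z(S)=\rk P_S$. We recall the result of~\cite{AKS} in the form that we
need.

\begin{lemma}[\cite{AKS}]\label{lemma:AKS}
If $ep(d+1)\le1$ then $z(S)\ge\frac d{d+1}\,z(S-f)$ for all $f\in S\subseteq F$.
Consequently, $z(S)>0$ and $z(S-\Gamma^+(T))\le4^{|T|}z(S)$ for all $S,T\subseteq F$.
\end{lemma}
\begin{proof}
We use induction on $|S|$. Let $S'=S-f-\Gamma(f)$. The restriction of $\Pi_f$ to
$K_{S-f}$ has kernel $K_S$ and rank at most $\rk(\Pi_fP_{S'})\le p\,z(S')$. By the
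induction hypothesis, $z(S')\le(1+1/d)^dz(S-f)\le e\,z(S-f)$. Hence
$z(S)\ge(1-ep)z(S-f)$, which gives the first claim. The second one follows from
$|\Gamma^+(T)|\le(d+1)|T|$ and $(1+1/d)^{d+1}\le4$.
\end{proof}

\subsection{Sparsity}
The {\em excess} of a set $T\subseteq F$ is
$$
\ex(T)=\sum_{f\in T}|\vbl(f)|-|\vbl(T)|.
$$
It is additive over the components of $T$.
\begin{definition}\label{def:sparse}
Let $s\ge1$ be a real number and $M\ge1$ an integer. An instance is
{\em $(s,M)$-sparse} if $\ex(T)\le s|T|$ for every connected $T$ with $|T|\le M$. For
such an instance we denote
\begin{equation}\label{eq:theta}
\lambda=p\,(2q^2)^s,\qquad\theta=ed\lambda.
\end{equation}
\end{definition}
We will always have $\theta<1$. This implies $ep(d+1)\le1$, so Lemma~\ref{lemma:AKS}
applies. It also implies $ed\le1/p\le q^k$.

A {\em cycle of length $j\ge2$} consists of distinct flaws $f_1,\ldots,f_j$ and distinct
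qudits $v_1,\ldots,v_j$ with $v_i\in\vbl(f_i)\cap\vbl(f_{i+1})$, where $f_{j+1}=f_1$.
The {\em girth} of an instance is the length of its shortest cycle. The girth is at
least $3$ if and only if the hypergraph is {\em linear}, i.e.\ any two flaws share at
most one qudit.

\subsection{Shadows}
We need a version of $\Pi_f$ that does not depend on some of the qudits of $f$. A
similar construction appears in the gluing lemma of~\cite{AKS}.
\begin{definition}
For $A\subseteq\vbl(f)$ the {\em shadow} $\Pi_{f,A}$ is the projector onto the span of
all vectors $X\psi$, where $\psi\in\im\Pi_f$ and $X$ is an operator acting on $A$.
\end{definition}
\begin{lemma}\label{lemma:shadow}
(a) $\Pi_{f,A}$ acts only on $\vbl(f)-A$. \\
(b) $\Pi_{f,\varnothing}=\Pi_f$, and $\Pi_{f,A}\le\Pi_{f,A'}$ if $A\subseteq A'$. \\
(c) $\rk\Pi_{f,A}\le p\,q^{2|A|}$.
\end{lemma}
\begin{proof}
The span is invariant under all operators on $A$ and all operators outside $\vbl(f)$.
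Both families are closed under taking adjoints, so $\Pi_{f,A}$ commutes with them. This
gives (a). Part (b) is immediate. Part (c) holds since the operators on $A$ have a basis
with at most $q^{2|A|}$ elements.
\end{proof}
For $I\subseteq F$ and $f\notin I$ we denote $\Pi^I_f=\Pi_{f,\,\vbl(f)\cap\vbl(I)}$. If
$\Pi^I_f\psi=0$ then flaw $f$ stays absent whatever is later done to the qudits in
$\vbl(I)$. For $S\subseteq F-I$ let $P^I_S$ be the projector onto
$\bigcap_{f\in S}\ker\Pi^I_f$, so that $P^\varnothing_S=P_S$.

\subsection{The ideal algorithm}
Algorithm~\ref{alg} maintains a set $C$ of {\em checked} flaws and a set $I$ of
{\em frozen} flaws. The strategy $\Lambda$ in line 3 may be randomized and may depend on
all previous measurement outcomes.

\begin{algorithm}[!h]
\caption{Measure and freeze. Input: strategy $\Lambda$.}\label{alg}
\begin{algorithmic}[1]
\STATE prepare the maximally mixed state, set $C=I=\varnothing$
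\STATE {\bf while} $C\cup I\ne F$ {\bf do}
\STATE ~~~~ select $f\in F-(C\cup I)$ according to $\Lambda$
\STATE ~~~~ perform the projective measurement $\{P^I_{C+f},\;1-P^I_{C+f}\}$
\STATE ~~~~ {\bf if} the first outcome occurs {\bf then} set $C\leftarrow C+f$
\STATE ~~~~ {\bf else} set $I\leftarrow I+f$ and $C\leftarrow C-\Gamma(f)$
\STATE {\bf end while}
\STATE for each component $T$ of $I$, replace the qudits in $\vbl(T)$ by a state that
is annihilated by $\Pi_f$ for all $f\in T$
\end{algorithmic}
\end{algorithm}

The measurement in line 4 is the one in the ideal channel of Gily\'en and
Sattath~\cite{GS}, with shadows in place of the original projectors. They follow a bad
outcome by a rotation and a resampling step. We do neither. As in Beck's
algorithm~\cite{Beck}, the flaw is set aside and is handled by brute force at the end.

\begin{proposition}\label{prop:ideal}
Suppose that $ep(d+1)\le1$. At the beginning of every iteration of
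Algorithm~\ref{alg} the state is supported on $\im P^I_C$. The algorithm makes at most
$m(d+1)$ iterations, and its output is supported on $K_F$.
\end{proposition}
\begin{proof}
Suppose that $P^I_C\psi=\psi$ before an iteration. The first outcome clearly preserves
the invariant. The second one produces the vector $(P^I_C-P^I_{C+f})\psi\in\im P^I_C$,
and $\Pi^{I+f}_g=\Pi^I_g$ for all $g\in C-\Gamma(f)$. So the invariant is preserved in
both cases.

Every iteration increases $|C|+(d+1)|I|$ by at least one, which bounds the number of
iterations. Line 8 is possible by Lemma~\ref{lemma:AKS}, and it removes all flaws in
$I$. For $f\notin I$ the state before line 8 is annihilated by $\Pi^I_f$. This remains
true afterwards by Lemma~\ref{lemma:shadow}(a), and $\Pi_f\le\Pi^I_f$.
\end{proof}

Thus, the only question is efficiency. Line 4 measures the exact kernel of a many-body
Hamiltonian that may have no gap, and line 8 takes time exponential in the size of the
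components.

\section{Our results}\label{sec:results}
We call a state {\em $\eps$-flawless} if it is within trace distance $\eps$ of a state
supported on $K_F$. Throughout, $\eps\in(0,\frac12)$ and $L=\log_2(4m/\eps)$. Running
times do not include the cost of evaluating $\Lambda$. First, we state the general
result.

\begin{theorem}\label{th:main}
Suppose that the instance is $(s,M)$-sparse and $\theta<1$. Then, for any strategy
$\Lambda$ and any $\eta>0$, Algorithm~\ref{alg} can be simulated by a quantum algorithm
whose output is
$$
\Big(\frac{m\,\theta^M}{1-\theta}+\eta\Big)\mbox{-flawless}.
$$
Its running time is polynomial in the input length, $q^{kM}$ and $1/\eta$.
\end{theorem}

Next, we consider the counting problem.

\begin{theorem}\label{th:count}
Suppose that the instance is $(s,M)$-sparse with
$M\ge(\lceil L\rceil+1)(2+k\log_2q)$, and $\theta\le1/64$. Then $z(F)$ can be computed
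with relative error at most $\eps$ by a deterministic classical algorithm in time
polynomial in the input length and $q^{kL}$.
\end{theorem}

The next two theorems apply these results to concrete families of hypergraphs. In the
first one, all local parameters are constants.

\begin{theorem}\label{th:girth}
Fix $k,d,q,p$ with $2q^2\cdot epd<1$. There exists a constant $c$ such that the
following holds for all instances of girth at least $c\log L$.
\begin{itemize}\setlength\itemsep{0pt}
\item[(a)] An $\eps$-flawless state can be prepared in time polynomial in the input
length and $1/\eps$.
\item[(b)] If $2q^2\cdot epd<1/64$ then $z(F)$ can be computed with relative error
$\eps$ in deterministic time polynomial in the input length and $1/\eps$.
\end{itemize}
\end{theorem}

In the second one the girth may be constant, while the supports grow slowly.

\begin{theorem}\label{th:dense}
Let $\delta\in(0,1)$. Suppose that $epd\le q^{-\delta k}$ and one of the following
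holds:
\begin{itemize}\setlength\itemsep{0pt}
\item[(a)] the girth is at least $2r+1$ for an integer $r\ge1$, and
$\delta k\ge12\,L^{1/(r+1)}$;
\item[(b)] any two flaws share at most $t\ge1$ qudits, and
$\delta k\ge6\max\{t,\sqrt{tL}\}$.
\end{itemize}
Then an $\eps$-flawless state can be prepared in time polynomial in the input length,
$q^k$ and $(m/\eps)^{1/\delta}$.
\end{theorem}

\begin{remark}
Exact input is needed because, without a gap, $K_F$ is not a continuous function of the
projectors. If the projectors are known only approximately, replace each of them by a
projector over $\mathbb Q(i)$ of the same rank, at distance at most $\xi$ in operator
norm. Our hypotheses are unaffected, and the output violates each original flaw with
probability at most $\xi^2+\eps$.
\end{remark}

\myparagraph{Our techniques}
The projector $P^I_S$ is a polynomial in the shadows. If the gap is small then this
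polynomial has huge degree and huge coefficients, so norm estimates are of no use. We
work with ranks, which do not see the coefficients. There are two steps.
\begin{enumerate}
\item Consider a product of shadows. The first occurrence of each flaw contains a
low-rank factor that acts on previously untouched qudits, and this factor can be
swapped to the beginning of the product. It follows that there is one subspace of tiny
dimension such that {\em every} product involving a large connected set of flaws
vanishes on its orthogonal complement.
\item If the initial vector lies in this complement then all such products can be
deleted from the polynomial. What remains is a Hermitian operator with few terms, which
can be computed by inclusion-exclusion without knowing the polynomial. The current
vector has components only in its eigenspaces for $0$ and $1$. So line 4 reduces to
simulating this operator for a constant time.
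\end{enumerate}
Grouping products of local terms by their set of factors is standard in quantum cluster
expansions, see e.g.~\cite{Hastings}. The traces of our inclusion-exclusion operators
are the polymer weights used by Mann and Waite~\cite{MW}. We have no bound on these
weights for large sets, and so we cannot rely on convergence of the cluster expansion.
The swapping argument takes its place.

Step 1 is carried out in Section~\ref{sec:words}, and Theorem~\ref{th:main} is proved in
Section~\ref{sec:main}. Section~\ref{sec:examples} derives Theorems~\ref{th:girth}
and~\ref{th:dense}. Theorem~\ref{th:count} is proved in Appendix~\ref{sec:count}.

\section{Words and swapping}\label{sec:words}
A {\em letter} is a pair $(f,A)$ with $f\in F$ and $A\subseteq\vbl(f)$. A {\em word} is
a finite sequence of letters $W=(f_1,A_1)\ldots(f_t,A_t)$. We denote $|W|=t$,
$F(W)=\{f_1,\ldots,f_t\}$ and
$$
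\Pi_W=\Pi_{f_t,A_t}\cdots\Pi_{f_1,A_1},
$$
so the first letter acts first. For the empty word $\Pi_W=1$.

\begin{definition}
A word $W$ is {\em valid} if $A_i\subseteq\vbl(\{f_1,\ldots,f_{i-1}\})$ for all $i$. It
is {\em large} if $F(W)$ has a component with more than $M$ flaws.
\end{definition}

The following observation will be used twice.

\begin{lemma}\label{lemma:first}
Let $T$ be a component of $F(W)$. Suppose that $\Pi_{f,A}\psi=0$ for every letter
$(f,A)$ of $W$ with $f\in T$. Then $\Pi_W\psi=0$.
\end{lemma}
\begin{proof}
Consider the first letter whose flaw is in $T$. All earlier letters belong to other
components, and so act on other qudits. Thus, this letter can be swapped to the first
position, where it annihilates $\psi$.
\end{proof}

\subsection{Expanding kernel projectors}
For $I\subseteq F$, an {\em $I$-word} is a word whose letters all have the form
$(f,\vbl(f)\cap\vbl(I))$ with $f\notin I$. For $T\subseteq F-I$ define
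\begin{equation}\label{eq:Phi}
\Phi^I_T=\sum_{U\subseteq T}(-1)^{|T|-|U|}P^I_U.
\end{equation}
This operator is Hermitian, acts only on $\vbl(T)$, and has norm at most $2^{|T|}$.

\begin{lemma}\label{lemma:poly}
There exist real numbers $c_0=1,c_1,c_2,\ldots$, only finitely many of which are
non-zero, such that for all $I\subseteq F$ and $T\subseteq F-I$
\begin{equation}\label{eq:expand}
P^I_T=\sum_{W:\,F(W)\subseteq T}c_{|W|}\Pi_W,\qquad\quad
\Phi^I_T=\sum_{W:\,F(W)=T}c_{|W|}\Pi_W,
\end{equation}
where both sums are over $I$-words.
\end{lemma}
\begin{proof}
There are finitely many operators $H^I_T=\sum_{f\in T}\Pi^I_f$. Choose a polynomial
$h(x)=\sum_jc_jx^j$ with $h(0)=1$ that vanishes at all of their non-zero eigenvalues.
Then $P^I_T=h(H^I_T)$, and expanding the powers gives the first identity. The second
one follows by inclusion-exclusion.
\end{proof}
The algorithm never computes the numbers $c_j$.

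\subsection{Swapping low-rank factors to the front}
An {\em allocation} for a set $U\subseteq F$ is a mapping $o:\vbl(U)\to U$ such that
$v\in\vbl(o(v))$ for all $v$. Define
$$
E_o=\prod_{f\in U}\Pi_{f,\,\vbl(f)-o^{-1}(f)}.
$$
By Lemma~\ref{lemma:shadow}(a), the factors act on the disjoint sets $o^{-1}(f)$, so
$E_o$ is a projector. Let $E_U$ be the projector onto the span of the images of $E_o$
over all allocations $o$ for $U$. It acts only on $\vbl(U)$.

\begin{lemma}\label{lemma:swap}
(a) $\rk E_U\le p^{|U|}(2q^2)^{\ex(U)}$. In particular, $\rk E_U\le\lambda^{|U|}$ if the
instance is $(s,M)$-sparse and every component of $U$ has at most $M$ flaws. \\
(b) Let $W$ be a valid word, let $W'$ be a prefix of $W$, and let $U$ be a union of
components of $F(W')$. Then $\Pi_W=\Pi_WE_U$.
\end{lemma}
\begin{proof}
{\bf (a)~} For any allocation we have $\sum_{f\in U}|\vbl(f)-o^{-1}(f)|=\ex(U)$. So
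Lemma~\ref{lemma:shadow}(c) gives $\rk E_o\le p^{|U|}q^{2\ex(U)}$. Let $n_v$ be the
number of flaws in $U$ that contain qudit $v\in\vbl(U)$. The number of allocations is
$\prod_vn_v\le\prod_v2^{n_v-1}=2^{\ex(U)}$. This proves the first claim. The second one
follows from additivity of the excess.

\noindent{\bf (b)~} For $v\in\vbl(U)$ let $o(v)$ be the first flaw of $W'$ that contains
$v$. It belongs to $U$, since $U$ is a union of components of $F(W')$. Thus, $o$ is an
allocation.

Fix $f\in U$, and let $(f,A)$ be the first letter of $W'$ with flaw $f$. The set
$A'=\vbl(f)-o^{-1}(f)$ consists of those qudits of $f$ that belong to the flaws of
earlier letters. Since $W$ is valid, $A\subseteq A'$. Therefore
$\Pi_{f,A}=\Pi_{f,A}\Pi_{f,A'}$ by Lemma~\ref{lemma:shadow}(b). The factor $\Pi_{f,A'}$
acts only on $o^{-1}(f)$, and no earlier letter acts on these qudits. Swapping this
factor with all earlier letters gives $\Pi_{W'}=\Pi_{W'}\Pi_{f,A'}$.

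This holds for every $f\in U$, and so $\Pi_{W'}=\Pi_{W'}E_o$. Since $E_o=E_oE_U$, we get
$\Pi_{W'}=\Pi_{W'}E_U$. It remains to multiply on the left by the remaining letters of
$W$.
\end{proof}

\subsection{The exceptional subspace}
\begin{proposition}\label{prop:B}
Suppose that the instance is $(s,M)$-sparse and $\theta<1$. There exists a subspace
$\calB\subseteq\calH$ of dimension at most $m\theta^M/(1-\theta)$ such that
$\Pi_W\psi=0$ for every valid large word $W$ and every $\psi\in\calB^\perp$.
\end{proposition}
\begin{proof}
Call a pair $(g,U)$ a {\em seed} if $g\notin U$, the set $U+g$ is connected, $|U|\ge M$,
and every component of $U$ has at most $M$ flaws. Let $\calB$ be the span of the images
of $E_U$ over all seeds. By~\eqref{eq:animals} there are at most $m(ed)^j$ seeds with
$|U|=j$. Lemma~\ref{lemma:swap}(a) gives
$$
\dim\calB\;\le\;\sum_{j\ge M}m(ed)^j\lambda^j\;=\;\frac{m\,\theta^M}{1-\theta}.
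$$
Now consider a valid large word $W$. Let $W'$ be its longest prefix that is not large,
and let $g$ be the flaw of the next letter. Then $g\notin F(W')$, and the component of
$g$ in $F(W')+g$ has more than $M$ flaws. Write this component as $U+g$ with
$g\notin U$. The set $U$ is a union of components of $F(W')$, and each of them has at
most $M$ flaws. Thus, $(g,U)$ is a seed. By Lemma~\ref{lemma:swap}(b),
$\Pi_W\psi=\Pi_WE_U\psi=0$ for all $\psi\in\calB^\perp$.
\end{proof}
Note that the set $F(W)$ itself may be arbitrarily large and dense. Only a prefix of
$W$ was examined, which is why sparsity is needed only for small sets.

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}
We can assume that $\Lambda$ is deterministic, by conditioning on its random bits. Let
us run the loop of Algorithm~\ref{alg} on a unit vector $\psi_0\in\calB^\perp$ in place
of the maximally mixed state. A sequence of outcomes determines the sets $C,I$ and a
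{\em branch vector} $\psi$, obtained by applying the corresponding projectors to
$\psi_0$. We do not normalize $\psi$, so the sequence occurs with probability
$\|\psi\|^2$.

\subsection{Branch vectors}
\begin{lemma}\label{lemma:branch}
Every branch vector is a linear combination of vectors $\Pi_W\psi_0$, where $W$ is a
valid word with $I\subseteq F(W)$. In particular, it equals zero if $I$ has a component
with more than $M$ flaws.
\end{lemma}
\begin{proof}
We use induction on the number of iterations, starting with the empty word. If $W$ is
valid, $I\subseteq F(W)$ and $V$ is an $I$-word, then the concatenation $WV$ is valid.

After the first outcome the new vector is $P^I_{C+f}\psi$, and the claim follows
from~\eqref{eq:expand}. After the second outcome the new vector is
$(P^I_C-P^I_{C+f})\psi$, by the invariant in Proposition~\ref{prop:ideal}.
By~\eqref{eq:expand}, the operator $P^I_C-P^I_{C+f}$ is a linear combination of
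operators $\Pi_V$ over $I$-words $V$ with $f\in F(V)$. Hence $I+f\subseteq F(WV)$, as
required.

If $I$ has a component with more than $M$ flaws then all words in the combination are
large, and Proposition~\ref{prop:B} applies.
\end{proof}

\subsection{A local form of the measurement}
Given $C$, $I$ and the selected flaw $f$, define
\begin{equation}\label{eq:D}
D=-\sum_T\Phi^I_T,
\end{equation}
where the sum is over connected sets $T$ with $f\in T\subseteq C+f$ and $|T|\le M$.

\begin{lemma}\label{lemma:local}
Let $\psi$ be the branch vector before line 4, and let $P=P^I_{C+f}$. Then
$$
\tfrac12(1+e^{i\pi D})\psi=P\psi,\qquad\quad\tfrac12(1-e^{i\pi D})\psi=(1-P)\psi.
$$
\end{lemma}
\begin{proof}
By~\eqref{eq:expand}, $P\psi=\sum_Vc_{|V|}\Pi_V\psi$, where $V$ ranges over $I$-words
with $F(V)\subseteq C+f$. The empty word contributes $\psi$. Two kinds of non-empty
words contribute nothing.
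\begin{itemize}\setlength\itemsep{0pt}
\item Suppose that $F(V)$ has a component that does not contain $f$. This component
lies in $C$, and $P^I_C\psi=\psi$. So $\Pi_V\psi=0$ by Lemma~\ref{lemma:first}.
\item Suppose that $F(V)$ is connected and has more than $M$ flaws. Expand $\psi$ as in
Lemma~\ref{lemma:branch}. Each resulting word $WV$ is valid and large. So $\Pi_V\psi=0$
by Proposition~\ref{prop:B}.
\end{itemize}
For the remaining words, $F(V)$ is one of the sets $T$ in~\eqref{eq:D}. Grouping them by
$T$ and using~\eqref{eq:expand} gives $P\psi=\psi-D\psi$.

Next, $\Phi^I_TP=0$ for all non-empty $T\subseteq C+f$, since $P^I_UP=P$ for every term
of~\eqref{eq:Phi}. Therefore,
$$
D\,P\psi=0,\qquad\quad D\,(1-P)\psi=D\psi=(1-P)\psi.
$$
It follows that $e^{i\pi D}\psi=P\psi-(1-P)\psi$, which is equivalent to the claim.
\end{proof}
The operator $D$ need not be a projector, and its norm may be large. The lemma only
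concerns its action on branch vectors.

\subsection{Proof of Theorem~\ref{th:main}: a wrap-up}
We modify Algorithm~\ref{alg} in two ways.
\begin{itemize}\setlength\itemsep{0pt}
\item In line 4, prepare an ancilla qubit in the state $|+\rangle$, apply $e^{i\pi D}$
controlled on it, and measure it in the basis $|+\rangle,|-\rangle$. The two outcomes
act on the system as $\frac12(1+e^{i\pi D})$ and $\frac12(1-e^{i\pi D})$.
\item If $I$ acquires a component with more than $M$ flaws, stop and output an
arbitrary state.
\end{itemize}
Suppose that the initial vector lies in $\calB^\perp$. By Lemma~\ref{lemma:local} and
induction, the modified algorithm has the same branch vectors as the ideal one. By
Lemma~\ref{lemma:branch}, it stops early with probability zero. So by
Proposition~\ref{prop:ideal} its output is supported on $K_F$.

The maximally mixed state is a mixture of the maximally mixed states on $\calB$ and
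$\calB^\perp$, in which the former has weight $\dim\calB$. Hence the output of the
modified algorithm is $(m\theta^M/(1-\theta))$-flawless.

It remains to bound the running time. By~\eqref{eq:animals} and $ed\le q^k$, the
sum~\eqref{eq:D} has at most $Mq^{kM}$ terms, and the sets $T$ can be listed by growing
them one flaw at a time. Each term has norm at most $2^M$ and acts on a space with at
most $q^{kM}$ basis states. It can be computed exactly from~\eqref{eq:Phi} by Gaussian
elimination. By the Trotter formula~\cite{Lloyd}, the controlled operator $e^{i\pi D}$
can be approximated in operator norm to within $\eta'$ by a product of
${\rm poly}(q^{kM},1/\eta')$ controlled exponentials of single terms. Each of these is a
unitary of size at most $2q^{kM}$, and is compiled into elementary gates by brute force.
The states in line 8 also have at most $q^{kM}$ amplitudes, and are computed and prepared
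in the same way.

There are at most $m(d+1)$ measurements and at most $m$ state preparations. Performing
each of them with accuracy $\eta/(2m(d+2))$ changes the output by at most $\eta$ in
trace distance. This proves Theorem~\ref{th:main}.

\section{Examples of sparse instances}\label{sec:examples}
\subsection{Hypergraphs of large girth}
We use the Moore bound of Alon, Hoory and Linial~\cite{AHL}: a graph with average
degree $a\ge2$ and girth at least $2r+1$ has at least
$1+a\sum_{i=0}^{r-1}(a-1)^i$ vertices, and therefore at least $(a-1)^r$.

\begin{proposition}\label{prop:girth}
An instance of girth at least $2r+1$, $r\ge1$, is
$\big(\frac12(1+M^{1/r}),\,M\big)$-sparse for every $M$.
\end{proposition}
\begin{proof}
Let $1\le|T|\le M$. Build a multigraph $G$ on $T$ as follows: for each qudit
$v\in\vbl(T)$, join the flaws of $T$ that contain $v$ by a path, and label its edges
with $v$. Then $G$ has $\ex(T)$ edges.

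Consider a cycle of length $j\ge2$ in $G$. It uses at least two labels, since each label
class is a path. Split the cycle into maximal runs of equal labels, and replace a run
with label $v$ and endpoints $f,g$ by the sequence $f,v,g$. This gives a closed walk of
length at most $2j$ in the incidence graph of flaws and qudits. The walk never
backtracks, so it contains a cycle of the incidence graph. Thus, the instance has a
cycle of length at most $j$, and $j\ge2r+1$.

So $G$ is a simple graph of girth at least $2r+1$. By the Moore bound, its average
degree $2\ex(T)/|T|$ is at most $1+M^{1/r}$. (This is trivial if the average degree is
below $2$.)
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:girth}]
For (a), choose a constant $s>1$ such that $\theta=epd(2q^2)^s<1$. Let $M=O(L)$ be the
least positive integer with $m\theta^M/(1-\theta)\le\eps/2$. By
Proposition~\ref{prop:girth}, the instance is $(s,M)$-sparse if its girth is at least
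$2r+1$ for an integer $r\ge\max\{1,\log M/\log(2s-1)\}$. This holds if $c$ is large
enough. Now apply Theorem~\ref{th:main} with $\eta=\eps/2$, and note that
$q^{kM}=(m/\eps)^{O(1)}$.

For (b), choose $s>1$ such that $\theta\le1/64$, let $M=O(L)$ be the least integer
allowed in Theorem~\ref{th:count}, and argue in the same way.
\end{proof}

\subsection{Hypergraphs with short cycles}
\begin{proof}[Proof of Theorem~\ref{th:dense}]
Let $s=\delta k/6$. In both cases $s\ge1$. Since $2q^2\le q^3$, we have
$\theta\le q^{-6s}q^{3s}=q^{-3s}\le\frac12$. Let
$$
M=\Big\lceil\frac{\log_q(4m/\eps)}{3s}\Big\rceil\;\le\;1+\frac L{3s}.
$$
Then $m\theta^M/(1-\theta)\le\eps/2$ and $q^{kM}\le q^k(4m/\eps)^{2/\delta}$. By
Theorem~\ref{th:main} with $\eta=\eps/2$, it suffices to show that the instance is
$(s,M)$-sparse.

\noindent{\bf (a)~} We have $s\ge2L^{1/(r+1)}$, and so $s\ge2$ and $L/s\le s^r/4$. This
gives $M\le1+s^r/12\le s^r$. Hence $\frac12(1+M^{1/r})\le s$, and
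Proposition~\ref{prop:girth} applies.

\noindent{\bf (b)~} Adding the flaws of $T$ one at a time shows that
$\ex(T)\le t\binom{|T|}2$. We have $t\le s$ and $tL\le s^2$. So for $|T|\le M$
$$
\frac{\ex(T)}{|T|}\;\le\;\frac{tM}2\;\le\;\frac t2+\frac{tL}{6s}\;\le\;s.\qedhere
$$
\end{proof}

\subsection{Application: quantum $k$-SAT}\label{sec:qsat}
In quantum $k$-SAT each flaw is a projector onto a single vector on $k$ qubits, so
$q=2$ and $p=2^{-k}$. Suppose that every qubit belongs to at most $\Delta$ flaws. Then
$d<k\Delta$, and a flawless state exists if $\Delta\le2^k/(ek)$~\cite{AKS}. For generic
projectors a flawless {\em product} state exists only if the flaws can be matched to
distinct qubits~\cite{Laumann}. Hence entanglement is generically unavoidable as soon as
$m>n$.

Let $\eps=1/{\rm poly}(m)$. Our results give polynomial-time preparation of an
$\eps$-flawless state, for every choice of projectors, in each of the following cases.
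Here $\delta$ and $r$ are fixed, and the constants in $\Omega(\cdot)$ must be
sufficiently large.
\begin{center}
\begin{tabular}{l|l|l}
hypergraph & arity & degree \\ \hline
any linear hypergraph & $k=\Omega(\sqrt{\log m})$ & $\Delta\le2^{(1-\delta)k}/(ek)$ \\
girth at least $2r+1$ & $k=\Omega((\log m)^{1/(r+1)})$ & $\Delta\le2^{(1-\delta)k}/(ek)$ \\
girth $\Omega(\log\log m)$ & any fixed $k$ & $\Delta\le2^k/(8ek)$
\end{tabular}
\end{center}
In the last case the ground space dimension can be approximated in deterministic
polynomial time if $\Delta\le2^k/(512ek)$.

None of these conditions implies a gap. Take two flaws that share one qubit, and let
them project onto $|0\ldots0\rangle|0\rangle$ and
$|0\ldots0\rangle(\cos\alpha\,|0\rangle+\sin\alpha\,|1\rangle)$, with the shared qubit
written last. Their sum has the eigenvalue $1-\cos\alpha$, which can be exponentially
small in the input length. So the uniform gap of~\cite{GS} can be exponentially small on
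every linear hypergraph with two intersecting edges.

\appendix
\section{Counting flawless states: Proof of Theorem~\ref{th:count}}\label{sec:count}
In this section all words are $\varnothing$-words, and so all of them are valid. We
write $\Phi_T=\Phi^\varnothing_T$ and $w_T=\tr\Phi_T$. By~\eqref{eq:Phi} we have
$z(S)=\sum_{V\subseteq S}w_V$, and $w_V$ is multiplicative over the components of $V$.
By~\eqref{eq:expand} and Lemma~\ref{lemma:swap}(b), $\Phi_T=\Phi_TE_T$. Since the trace
is at most the norm times the rank,
\begin{equation}\label{eq:w}
|w_T|\le(2\lambda)^{|T|}\qquad\mbox{for }|T|\le M.
\end{equation}
Fix $f\in S\subseteq F$ and an integer $\ell$ with $1\le\ell\le\lceil L\rceil$. Sorting
the sets $V$ by the component that contains $f$ gives
\begin{equation}\label{eq:rec}
z(S)=z(S-f)+\sum_Tw_T\,z(S-\Gamma^+(T))+R.
\end{equation}
Here $T$ ranges over connected sets with $f\in T\subseteq S$ and $|T|\le\ell$. The
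remainder $R$ is the sum of $w_V$ over all $V\subseteq S$ in which $f$ lies in a
component with more than $\ell$ flaws. Most of these terms are not covered
by~\eqref{eq:w}, so we bound them in groups.

\begin{lemma}\label{lemma:R}
$|R|\le3\cdot4^{-\ell-1}z(S)$.
\end{lemma}
\begin{proof}
Let $N=\ell+1$, so that $M\ge N(2+k\log_2q)$. Fix an order on $F$. Given a set $V$ that
contributes to $R$, start with $T=\{f\}$ and repeat the following until $|T|=N$: take
the first unexamined flaw of $S-T$ adjacent to $T$, add it to $T$ if it lies in $V$, and
reject it otherwise. The final set $T$ determines the whole run, since running the
procedure on $T$ itself gives the same answers. Let $Q$ be the set of flaws in $S-T$
that were not rejected. Then $Q\supseteq S-\Gamma^+(T)$, and the sets $V$ leading to $T$
are exactly those with $T\subseteq V\subseteq T\cup Q$. Thus, $R=\sum_T\tr\Psi_T$, where
$T$ ranges over connected subsets of $S$ of size $N$ that contain $f$, and
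$$
\Psi_T\;=\sum_{W:\,T\subseteq F(W)\subseteq T\cup Q}c_{|W|}\Pi_W
\;=\;\sum_{U\subseteq T}(-1)^{|T|-|U|}P_{U\cup Q}.
$$
The second expression shows that $\|\Psi_T\|\le2^N$ and $\Psi_T=\Psi_TP_Q$.

We now bound the rank of $\Psi_T$. Consider a word $W$ in the first expression with
$\Pi_WP_Q\ne0$. By Lemma~\ref{lemma:first}, for every prefix $W'$ of $W$ each component
of $F(W')$ meets $T$, and so $F(W')\cup T$ is connected. If $|F(W)|\le M$, take $W'=W$.
Otherwise take a prefix $W'$ with $|F(W')\cup T|=M$. In both cases $F(W')$ belongs to
the family $\calV_T$ of sets $V$ such that $V\cup T$ is connected and
$$
\mbox{(i)~ $V\supseteq T$ and $|V|\le M$,\qquad or\qquad(ii)~ $|V\cup T|=M$.}
$$
By Lemma~\ref{lemma:swap}(b), $\Pi_W=\Pi_WE_{F(W')}$. So $\Psi_T$ annihilates every
vector that is annihilated by $E_VP_Q$ for all $V\in\calV_T$. Using
Lemmas~\ref{lemma:swap}(a) and~\ref{lemma:AKS}, we get
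$$
\rk\Psi_T\;\le\sum_{V\in\calV_T}\rk(E_VP_Q)
\;\le\sum_{V\in\calV_T}\rk\big(E_VP_{S-\Gamma^+(V\cup T)}\big)
\;\le\;z(S)\sum_{V\in\calV_T}\lambda^{|V|}\,4^{|V\cup T|}.
$$
Finally, we sum over pairs $(T,V)$, grouping them by the connected set $V\cup T\ni f$. A
set of size $j$ arises from at most $2^j$ pairs of type (i). A set of size $M$ arises
from at most $3^M$ pairs of type (ii), and for them $|V|\ge M-N$.
Using~\eqref{eq:animals}, $\theta\le1/64$ and $q^{-k}\le\lambda\le1$, we obtain
$$
\frac{|R|}{z(S)}\;\le\;\sum_{j\ge N}(16\theta)^j+(24\theta)^M\lambda^{-N}
\;\le\;\frac43\cdot4^{-N}+2^{-M}q^{kN}\;\le\;3\cdot4^{-N}.\qedhere
$$
\end{proof}

The rest is a truncated recursion for ratios, in the style of correlation decay
algorithms~\cite{Weitz}. Let $\rho(S,f)=z(S)/z(S-f)$. By Lemma~\ref{lemma:AKS}, this
number lies in $J=[\frac d{d+1},1]$. For a set $T$ in~\eqref{eq:rec}, list the flaws of
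$(S\cap\Gamma^+(T))-f$ as $f_1,\ldots,f_j$, where $j<(d+1)|T|$. Put $S_1=S-f$ and
$S_{i+1}=S_i-f_i$. Dividing~\eqref{eq:rec} by $z(S-f)\ge z(S)$ and using
Lemma~\ref{lemma:R} gives
\begin{equation}\label{eq:ratio}
\Big|\;\rho(S,f)-1-\sum_Tw_T\prod_{i=1}^j\frac1{\rho(S_i,f_i)}\;\Big|
\;\le\;3\cdot4^{-\ell-1}\;\le\;\frac38\cdot2^{-\ell}.
\end{equation}
Define $\hat\rho_0(S,f)=1$. For $\ell\ge1$ compute
$$
1+\sum_Tw_T\prod_{i=1}^j\frac1{\hat\rho_{\ell-|T|}(S_i,f_i)},
$$
round it with error at most $2^{-\ell}/8$, and let $\hat\rho_\ell(S,f)$ be the nearest
point of $J$.

We claim that $|\hat\rho_\ell(S,f)-\rho(S,f)|\le2^{-\ell}$ for all
$\ell\le\lceil L\rceil$. This is clear for $\ell=0$. For the induction step, consider a
set $T$ of size $t$. Replacing the factors one at a time shows that the two products
differ by at most
$$
j\,(1+1/d)^{j+1}\,2^{t-\ell}\;\le\;(d+1)\,t\,8^t\,2^{-\ell}.
$$
By~\eqref{eq:animals} and~\eqref{eq:w}, the total error caused by all sets $T$ is at
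most
$$
\sum_{t\ge1}(ed)^{t-1}(2\lambda)^t(d+1)\,t\,8^t\,2^{-\ell}
\;\le\;2^{-\ell}\sum_{t\ge1}t\,(16\theta)^t\;\le\;\frac49\cdot2^{-\ell}.
$$
Together with~\eqref{eq:ratio} and the rounding error this gives the claim, since
$\frac49+\frac38+\frac18<1$.

The number $z(F)$ is a telescoping product of $m$ ratios $\rho(S,f)$, each at least
$\frac12$. With $\ell=\lceil L\rceil$ each ratio is found with relative error at most
$\eps/(2m)$, and so the product has relative error at most $\eps$. A call with
parameter $\ell$ makes at most $(ed)^{t-1}(d+1)t$ calls with parameter $\ell-t$. Hence
there are $(O(d))^{\ell}=q^{O(kL)}$ calls per ratio. Each weight $w_T$ is computed
exactly from~\eqref{eq:Phi}, using matrices of size at most $q^{k\ell}$. This proves
Theorem~\ref{th:count}.

\end{document}
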